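\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\Tr}{\mathcal T}
\newcommand{\Ob}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Observability under the weak geometric control condition]
{Observability of the Wave Equation under the Weak Geometric Control Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A18, 35L05, 93B07}

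\begin{document}

\begin{abstract}
We consider waves on a compact Riemannian manifold, observed from an interior or boundary region $G$, and ask when they can be recovered with a loss of finitely many derivatives. It is classical that every ray must meet the closure $\overline G$.

We prove that this necessary condition is also sufficient when $G$ satisfies an interior ball condition. On closed manifolds nothing else is assumed. When there is a boundary, glancing rays must satisfy the usual geometric control condition. We obtain the corresponding characterization for the sidewise observation of hyperbolic boundary sources, with no concavity assumption. The underlying microlocal theorem fails for regions of class $C^{1,\alpha}$, for every $\alpha<1$.

The proof uses a maximum principle for the Gaussian wave packet transform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

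\subsection{General setting}
Let $\overline\Omega$ be a smooth, compact, connected Riemannian manifold of dimension $n\ge2$, with interior $\Omega$ and boundary $\p\Omega$, possibly empty. We write $\Delta$ for the Laplacian associated with the metric and a smooth positive density. This includes $\operatorname{div}(A(x)\nabla)$ on a smooth bounded domain of $\R^n$. Consider the system
\begin{equation}\label{wave}
\begin{cases}
Pu=\p_t^2u-\Delta u=0&\text{in }\R\times\Omega,\\
u=0&\text{on }\R\times\p\Omega,\\
(u,\p_tu)_{|t=0}=U.
\end{cases}
\end{equation}
The data are measured in the spaces
$$\X^s=D\big((1-\Delta)^{s/2}\big)\times D\big((1-\Delta)^{(s-1)/2}\big),\qquad s\in\R,$$
built on the Dirichlet Laplacian. The energy space is $\X^1$.

We treat interior and boundary measurements together. Let $Y$ be the disjoint union of the manifolds $\Omega$ and $\p\Omega$, and set
$$\Ob u=u\ \text{ on }\R\times\Omega,\qquad \Ob u=\p_nu\ \text{ on }\R\times\p\Omega .$$
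The map $U\mapsto\Ob u$ is bounded from $\X^1$ to $L^2((0,T)\times Y)$, see \cite{LLT}. The observation region is a nonempty, relatively compact open set $G\subset Y$. It has an interior part, at positive distance from $\p\Omega$, and a boundary part. One of the two may be empty.

Given a weight $\theta$ on $G$, we study \emph{observability with a finite loss}: the existence of $N\geq0$ and $C>0$ such that
\begin{equation}\label{obs}
\|U\|_{\X^{-N}}^2\le C\int_0^T\!\!\int_G\theta\,|\Ob u|^2\qquad\text{for all }U\in\X^1 .
\end{equation}

\subsection{Geometry of the observation region}
We use only the following regularity.

\smallskip
\textbf{Assumption A1.}
{\it The set $G$ is a union of open geodesic balls of $Y$ of one fixed small radius. The weight $\theta$ is bounded and measurable, vanishes outside $G$, and satisfies $\theta\ge c\min(1,\dist(\cdot,\p G))^\beta$ on $G$, for some $c>0$ and $\beta\ge0$.}
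\smallskip

For instance, $G$ may be any region with a $C^{1,1}$ edge $\p G$, or a finite union of such regions. The weight may be $1_G$, or a cutoff vanishing to finite order at the edge.

\subsection{Motivation}
Following the one-dimensional work \cite{SZ}, Dehman and Zuazua \cite{DZ} studied the recovery of a boundary source from the flux measured on another part of the boundary. They proved a Lipschitz estimate for suitable sources on a concave part of the boundary, provided all emitted rays reach the open measurement set. They also showed that unrestricted sources entail a loss of infinitely many derivatives. This leads us to ask for the exact geometric frontier between a finite and an infinite loss.

The question already arises for the classical problem \eqref{obs}, where two conditions are known.
\begin{itemize}
\item If every ray meets the open set $G$ at a nondiffractive point, observability holds with no loss. This is the theorem of Rauch and Taylor \cite{RT} and of Bardos, Lebeau and Rauch \cite{BLR}.
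\item If some ray misses $\overline G$, Gaussian beams \cite{Ra} show that \eqref{obs} fails for every $N$.
\end{itemize}
Burq and G\'erard \cite{BG2} call the requirement that every ray meet $\overline G$ the \emph{weak geometric control condition}. The same gap between the open and the closed set separates the stability and instability theorems of thermoacoustic tomography \cite{SU,Ng}.

Results inside the gap use additional structure. Estimates without loss are known for the hemisphere \cite{Le} and, on $\T^2$, for certain polygonal or Sobolev weights \cite{BG2,JS}. Polynomial decay of damped waves is known on flat tori \cite{AL}, and for dampings that vanish only on a thin set \cite{LL,BZ}. To our knowledge, there was no general theorem for rays that merely touch $\overline G$, perhaps at finitely many instants.

We prove that \emph{the weak condition is sufficient for \eqref{obs}}, provided glancing rays, if there are any, satisfy the usual condition. We assume nothing about the dynamics near the rays that only touch $\overline G$, their number, or their order of contact with the edge.

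The difficulty is one of scales. At frequency $1/h$, smallness on $G$ spreads beyond the edge by about $h\log(1/h)$. The uncertainty principle, however, locates a ray only to within $\sqrt h$. The usual defect measures see neither scale. Our argument selects one point of phase space, a weighted maximum of the wave packet transform. A Hopf type lemma shows that the ray through this point misses $\overline G$. Since the same point works for all the pieces of the edge, these never have to be compared with one another.

The ingredients are classical: propagation of coherent states \cite{CR}, the two-constants theorem and the Poisson inequality. Maximum principles for such transforms are familiar in analytic microlocal analysis \cite{Sj}. We have not seen them used for this question.

\subsection{Extensions and open problems}
Three questions are not settled here.
\begin{itemize}
\item We do not determine the best exponent $N$. In particular, we do not solve the conjecture of \cite{BG2} on estimates without loss for measurable weights.
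\item We do not treat rays that both glance on $\p\Omega$ and fail the condition of \cite{BLR}.
\item Proposition \ref{max} concerns general Fourier integral operators. We expect it to apply to other problems with partial data.
\end{itemize}

\subsection{Structure of the paper}
Section \ref{s2} contains the statements. Section \ref{s3} collects standard facts on rays and wave packets. The maximum principle is proved in Section \ref{s4}, the positive results in Section \ref{s5}, and the negative ones in Section \ref{s6}.

\section{Statement of the results}\label{s2}

\subsection{Observability with a finite loss}
A \emph{ray} is a generalized bicharacteristic of $P$ with $|\tau|=1$, parametrized by $t$. It is \emph{transversal} on an interval if it has no glancing point there. We say that a ray $\gamma$ is \emph{screened} on a compact interval $J$ if every ray sufficiently close to $\gamma$ meets $\overline G$ at some time of $J$.

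The positive results all follow from the next theorem.

\begin{theorem}\label{micro}
Assume A1. Let $u$ be a finite energy solution of $Pu=0$ in $I\times\Omega$, where $I$ is an open interval. Suppose that its Dirichlet trace $g$ vanishes near $I\times(\overline G\cap\p\Omega)$, and that
$$\theta^{1/2}\Ob u\in C^\infty(I;L^2(Y)).$$
Let $\gamma$ be a ray that is transversal, screened and disjoint from $\WF(g)$ on a compact interval $J\subset I$. Then $u$ is microlocally smooth along $\gamma_{|J}$.
\end{theorem}

In Theorems \ref{main} and \ref{side} we suppose, as usual, that geodesics have no contact of infinite order with $\p\Omega$. Fix $T_0>0$.

\smallskip
\textbf{Assumption A2.}
{\it Every ray that has a glancing point during $[0,T_0]$ meets $G$ at a nondiffractive point during $[0,T_0]$.}

\begin{theorem}\label{main}
Assume A1.
\begin{enumerate}
\item If A2 holds and every ray meets $\overline G$ during $[0,T_0]$, then for every $T>T_0$ estimate \eqref{obs} holds for some $N$ and $C$.
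\item If \eqref{obs} holds for some $N$ and $C$, then every ray meets $\overline G$ during $[0,T]$.
\end{enumerate}
\end{theorem}

On a closed manifold A2 is empty. The infimum of the times for which \eqref{obs} holds is then exactly the time needed for all geodesics to meet $\overline G$. We also obtain the following.

\begin{corollary}\label{decay}
Suppose that $\p\Omega=\emptyset$, that A1 holds, and that every geodesic of length $T_0$ meets $\overline G$. There is $N$ such that
\begin{equation}\label{quasi}
\|\varphi\|_{L^2}\le C\lambda^N\big(\|\theta^{1/2}\varphi\|_{L^2}+\|(\Delta+\lambda^2)\varphi\|_{L^2}\big),\qquad\lambda\ge1,\ \varphi\in H^2 .
\end{equation}
For $t\geq1$, the energy of the solution of $Pu+\theta\p_tu=0$ with data $U\in\X^2$ is at most $Ct^{-1/(N+1)}\|U\|^2_{\X^2}$.
\end{corollary}

\begin{rema}
\begin{enumerate}
\item Some loss is unavoidable in general. For a continuous boundary weight, the estimate without loss requires all rays to meet the open set $G$ \cite{BG1}. On a closed manifold it fails as soon as one geodesic spends zero time in $\overline G$ \cite{HPT}.
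\item By duality, \eqref{obs} says that all data in $\X^{N+1}$ can be driven to rest in time $T$ by $L^2$ controls acting on $G$.
\item In a strictly convex planar domain observed from the boundary, A2 holds whenever $T_0$ exceeds the perimeter. For example, a half circle observes the disc with a finite loss. Indeed, the reflection points of a ray advance by a constant angle of at most $\pi$, so they cannot jump over a closed half circle.
\end{enumerate}
\end{rema}

\subsection{Sidewise observability}
Let $O,O'$ be nonempty open subsets of $\p\Omega$ with disjoint closures. Take $G=O'$, $\theta=1_{O'}$ and $\Gamma_M=(0,M)\times O$. For $g\in H^1(\R\times\p\Omega)$ supported in $\overline\Gamma_M$, let $u$ solve
\begin{equation}\label{source}
Pu=0,\qquad u_{|\R\times\p\Omega}=g,\qquad u=0\ \text{ for }t\le0 .
\end{equation}
Sources that concentrate in the elliptic region are invisible \cite{DZ}. We therefore fix a closed conic set $K$ of hyperbolic points over $\overline\Gamma_M$, and look for the estimate
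\begin{equation}\label{obs-side}
\|g\|_{H^1}\le C\big(\|\p_nu\|_{H^N(0,T;L^2(O'))}+\|Qg\|_{H^N}\big)
\end{equation}
for all smooth $g$ supported in $\overline\Gamma_M$. Here $Q$ is some pseudo-differential operator of order $0$, with compactly supported kernel, whose microsupport is disjoint from $K$. Thus \eqref{obs-side} says that sources microlocalized near $K$ are observable with a finite loss.

Let $T>M+\max_{\overline O}\dist(\cdot,O')$, the distance being taken in $\overline\Omega$. For $\varrho\in K$, let $\gamma_\varrho$ be the ray leaving $\varrho$. Let $I_\varrho$ be the open time interval from $\varrho$ to the first return of $\gamma_\varrho$ to $K$, or to time $T$ if it does not return.

\smallskip
\textbf{Assumption A3.}
{\it If $\gamma_\varrho$ has a glancing point during $I_\varrho$, it meets $O'$ at a nondiffractive point during $I_\varrho$.}

\begin{theorem}\label{side}
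Assume A1 and A3.
\begin{enumerate}
\item If every $\gamma_\varrho$, $\varrho\in K$, is screened on a compact subinterval of $I_\varrho$, then \eqref{obs-side} holds for some $N$, $C$ and $Q$.
\item Suppose that $K$ lies over the open set $\Gamma_M$. If the condition in (1) fails, no estimate \eqref{obs-side} holds in any time $T'<T$.
\end{enumerate}
\end{theorem}

\begin{rema}
No concavity is required. In a strictly convex domain, a case excluded in \cite{DZ}, rays that start transversally never glance, so A3 is automatic. On the other hand, under its stronger geometric hypotheses, \cite{DZ} obtains an estimate with no loss, and it also considers other classes of sources.
\end{rema}

\subsection{On the lack of observability for rough edges}
Theorem \ref{micro} covers edges of class $C^{1,1}$. This is optimal in the H\"older scale.

\begin{theorem}\label{rough}
Let $\Omega$ be the product of a circle and a two-dimensional hemisphere, and let $0<\alpha<1$. There are an open set $G\subset\p\Omega$ with a $C^{1,\alpha}$ edge, a periodic transversal ray $\gamma$ screened on $[0,5\pi]$, and a finite energy solution $u$ of \eqref{wave} that is singular along $\gamma$ and satisfies $\p_nu\in C^\infty(\R;L^2(G))$.
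\end{theorem}

\section{Some Geometric Facts, Operators and Wave Packets}\label{s3}

\subsection{Generalized bicharacteristic rays}
A nonzero covector $(\tau,\eta)$ on $\R\times\p\Omega$ is hyperbolic, glancing or elliptic when $|\eta|<|\tau|$, $|\eta|=|\tau|$ or $|\eta|>|\tau|$, respectively. A boundary point of a ray is \emph{nondiffractive} if the corresponding geodesic, in an extension of the manifold, leaves $\overline\Omega$ at arbitrarily small times. Interior points count as nondiffractive.

A ray that meets $G$ at a nondiffractive point is screened on any compact neighborhood of that time. At a boundary point, this is because a nearby ray that avoided the boundary would be a geodesic, and would leave $\overline\Omega$.

Let $Pu=0$, with Dirichlet trace $g$. We use four standard facts.
\begin{itemize}
\item[(F1)] Away from $\WF(g)$, the wave front set of $u$ up to the boundary lies in the characteristic set and is invariant along rays \cite{MS}, \cite[Ch.~24]{Ho}. In the interior, and on the boundary where $g$ vanishes, $\WF(\Ob u)\subset\{|\eta|\le|\tau|\}$.
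\item[(F2)] If both Cauchy data are smooth near a nondiffractive boundary point, $u$ is microlocally smooth at that point \cite[Thm.~2.2]{BLR}.
\item[(F3)] Near a hyperbolic point, $u$ is the sum of an incoming and an outgoing wave. Their traces add up to $g$. Their normal derivatives are obtained from their traces by elliptic operators with opposite principal symbols. The traces of each wave on two hypersurfaces transversal to its ray are related microlocally by an elliptic Fourier integral operator, associated with transport along the rays \cite[Ch.~VIII--IX]{Tay}.
\item[(F4)] A compact transversal ray segment carries Gaussian beams of frequency $1/h$ and energy one. They satisfy the equation, and the Dirichlet condition at the reflections, up to $O(h^\infty)$. They are $O(h^\infty)$ microlocally away from the segment \cite{Ra}.
\end{itemize}
In the absence of contacts of infinite order, the ray flow is continuous, and on a bounded time interval every ray is a limit of transversal rays \cite{MS}, \cite[\S24.3]{Ho}.

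\subsection{Semiclassical operators}
We follow \cite{Zw}. We write $\Op_h^w$ for the Weyl quantization, $\WF_h$ for the semiclassical wave front set, and $\pi$ for the projection $T^*\R^n\to\R^n$. For a distribution independent of $h$, $\WF_h$ and $\WF$ agree at nonzero covectors.

Let $\kappa:\mathcal U\to T^*\R^n$ be a canonical transformation. Let $B$ be a semiclassical Fourier integral operator of order $0$, with compactly supported kernel, that quantizes $\kappa^{-1}$ and is elliptic on $\kappa(\mathcal U)$. Let $\rho$ be a smooth real function on $\R^n$, and let $\mathcal U'\Subset\mathcal U$. By Egorov's theorem,
\begin{equation}\label{egorov}
\rho B^*=B^*F\ \text{ microlocally on }\mathcal U',\qquad F=\Op_h^w(f+hf_1).
\end{equation}
Here $f\in C_c^\infty$ is real and equals $\rho\circ\pi\circ\kappa$ on $\mathcal U'$, and all derivatives of $f_1$ are bounded uniformly in $h$. The bounds are uniform when $B,\kappa,\rho$ depend smoothly on a parameter in a compact set.

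\subsection{Wave packets}
For $z=(x,\xi)\in T^*\R^n$ and $q\in\mathcal S(\R^n)$, put
$$\Tr_zq(y)=h^{-n/4}e^{i\xi\cdot(y-x)/h}\,q\Big(\frac{y-x}{\sqrt h}\Big).$$
Let $\mathsf e(X)=\pi^{-n/4}e^{-|X|^2/2}$ and $\mathsf e_z=\Tr_z\mathsf e$. The wave packet transform of a bounded family $v=v_h$ in $L^2(\R^n)$ is $V(z)=(v,\mathsf e_z)$. A point lies outside $\WF_h(v)$ if and only if $V=O(h^\infty)$ uniformly near it \cite[Ch.~13]{Zw}. The inversion formula $v=(2\pi h)^{-n}\int V(z)\mathsf e_z\,dz$ gives, for every $k$,
\begin{equation}\label{repro}
|(v,\Tr_zq)|\le C_k\int_{\R^{2n}}|V(z+\sqrt hZ)|\,\langle Z\rangle^{-k}\,dZ,
\end{equation}
uniformly for $q$ in a bounded subset of $\mathcal S$.

We need the propagation of coherent states \cite{CR} in a form whose error vanishes at $s=0$.

\begin{lemma}\label{packet}
Let $F$ be as in \eqref{egorov}, and let $z_s=\exp(sH_f)z$. Then
\begin{equation}\label{Fe}
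F\mathsf e_z=\Tr_z\Big(f(z)\mathsf e+\sqrt h\,(\p_xf+i\p_\xi f)(z)\cdot X\mathsf e+hq_0\Big).
\end{equation}
For each fixed $k$ and $|s|\le1$, there is a real number $\vartheta$ such that
\begin{equation}\label{prop}
e^{-isF/h}\mathsf e_z=e^{i\vartheta/h}\,\Tr_{z_s}(\mathsf e+sq_1)+O_{L^2}(h^k).
\end{equation}
The profiles $q_0,q_1$ stay in a bounded subset of $\mathcal S$, uniformly in $h,z,s$.
\end{lemma}

\begin{proof}
The operator $\Tr_z^{-1}F\Tr_z$ is the Weyl quantization, with parameter $1$, of $(f+hf_1)(z+\sqrt hZ)$. Taylor's formula and $D_X\mathsf e=iX\mathsf e$ give \eqref{Fe}.

For \eqref{prop}, insert $e^{i\vartheta(s)/h}\Tr_{z_s}p(s)$ in the equation $(ih\p_s-F)\Psi=0$, with $\dot\vartheta=\xi_s\cdot\dot x_s-f(z_s)$ and $\vartheta(0)=0$. The terms of order $1$ and $\sqrt h$ cancel. There remains
$$i\p_sp\sim\big(Q_0(s)+h^{1/2}Q_1(s)+hQ_2(s)+\cdots\big)p .$$
The $Q_j$ have polynomial symbols with bounded coefficients. The symbol of $Q_0$ is a real quadratic form plus a constant, so its propagator preserves $\mathcal S$. We solve recursively for $p=\sum_{j\le2k}h^{j/2}p_j$, with $p_0(0)=\mathsf e$ and $p_j(0)=0$ for $j\ge1$. Then $p(0)=\mathsf e$ and $\p_sp$ is bounded in $\mathcal S$, so $p=\mathsf e+sq_1$. Since $F-F^*=O(h)$, the operators $e^{-isF/h}$ are uniformly bounded, and Duhamel's formula controls the remainder.
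\end{proof}

\section{Preliminary results}\label{s4}
From now on, $L=\log(1/h)$.

\subsection{Crossing the edge}
\begin{lemma}\label{spread}
Let $\|w\|_{L^2(\R^n)}\le1$, with $\widehat w$ supported in $\{|\eta|\le R/h\}$. Suppose that $w=O(h^\infty)$ uniformly on a ball $D$ of radius $r$. Then, for every fixed $A>0$, $w=O(h^\infty)$ uniformly on the $AhL$-neighborhood of $D$.
\end{lemma}

\begin{proof}
Let $\ell=AhL\le r$, and let $y\notin D$ satisfy $\dist(y,D)\le\ell$. Let $\nu$ be the unit vector from $y$ towards the center of $D$. The function $\lambda\mapsto w(y+\lambda\ell\nu)$ is entire. On the disc $|\lambda|\le3$ it is bounded by $Ch^{-n/2}e^{3R\ell/h}=Ch^{-n/2-3RA}$. On the segment $[1,2]$ it is bounded by $\sup_D|w|$. The two-constants theorem in the slit disc gives
$$|w(y)|\le\big(\sup\nolimits_D|w|\big)^{c}\,\big(Ch^{-n/2-3RA}\big)^{1-c},$$
with an absolute constant $c\in(0,1)$.
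\end{proof}

\subsection{A maximum principle}
Fix a family $v=v_h$ with $\|v\|_{L^2}\le1$, a point $z_0\in T^*\R^n$, a neighborhood $\mathcal U$ of $z_0$, and $r,R>0$. A \emph{screen} is a quadruple $(B,\kappa,w,D)$ with the following properties.
\begin{itemize}
\item[(S1)] $B$ and $\kappa$ are as in \eqref{egorov}.
\item[(S2)] $w=w_h$ satisfies $\|w\|_{L^2}\le1$, $\widehat w$ is supported in $\{|\eta|\le R/h\}$, and $v=Bw$ microlocally on $\mathcal U$.
\item[(S3)] $D\subset\R^n$ is a ball of radius $r$, and $\sup_D|w|=O(h^\infty)$.
\end{itemize}
A collection of screens is \emph{uniform} if the $O(h^\infty)$ bounds are uniform, the balls lie in a bounded set, and the pairs $(B,\kappa)$ belong to finitely many smooth families indexed by compact intervals.

\begin{proposition}\label{max}
Let a uniform collection of screens be given, and suppose that $z_0\in\WF_h(v)$. Then every neighborhood of $z_0$ contains a point $z$ such that $\pi\kappa(z)\notin\p D$ for every screen of the collection.
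\end{proposition}

\begin{proof}
Take $\delta>0$ so small that $\mathcal U'=\{|z-z_0|<3\delta\}\Subset\mathcal U$. We find $z$ within distance $\delta$ of $z_0$.

\smallskip
\emph{Step 1: choice of the point.} There are an integer $N_1\geq1$ and a sequence $h\to0$ along which $\max_{|z-z_0|\le\delta/2}|V(z)|\ge h^{N_1}$. We keep $h$ in this sequence. Let $\psi$ be a smooth function with values in $[0,N_1+1]$, equal to $0$ for $|z-z_0|\le\delta/2$ and to $N_1+1$ for $|z-z_0|\ge\delta$. Since $|V|\le1$, the function $|V|e^{-L\psi}$ attains its global maximum at a point $z=z_h$ with $|z-z_0|<\delta$. Thus
\begin{equation}\label{m1}
|V(z)|\ge h^{N_1},\qquad|V(z')|\le|V(z)|\,e^{L(\psi(z')-\psi(z))}\quad\text{for all }z'.
\end{equation}

We record two consequences. First, $e^{L(\psi(z'+\sqrt hZ)-\psi(z'))}$ is at most $2$ when $|Z|\le h^{-1/4}$ and $h$ is small. Otherwise it is at most $h^{-N_1-1}\le|Z|^{4N_1+4}$. Hence \eqref{repro} gives, for all $z'$ and for $q$ in a bounded subset of $\mathcal S$,
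\begin{equation}\label{m2}
|(v,\Tr_{z'}q)|\le C\,|V(z)|\,e^{L(\psi(z')-\psi(z))}.
\end{equation}
Second, put $b_j=(v,\Tr_z(X_j\mathsf e))/V(z)$. Differentiating the definition of $V$, we find at the point $z$
$$\p_{x_j}\log|V|=h^{-1/2}\operatorname{Re}b_j,\qquad\p_{\xi_j}\log|V|=h^{-1/2}\operatorname{Im}b_j .$$
At the maximum, $\nabla\log|V|=L\nabla\psi$. Therefore
\begin{equation}\label{m3}
|b_j|\le C\sqrt h\,L .
\end{equation}

\smallskip
\emph{Step 2: a holomorphic function.} We claim that $z_h$ has the required property for small $h$. If not, along a subsequence there are screens, depending on $h$, with $\pi\kappa(z)\in\p D$. Let $y_D$ be the center of $D$, and put
$$\rho(y)=\frac{r^2-|y-y_D|^2}{2r}.$$
Let $F$ and $f$ be given by \eqref{egorov}. Then $f(z)=0$. Choose $s_0\in(0,1]$, independent of the screen, such that $|z_s-z|\le\delta$ for $|s|\le s_0$.

Fix a large number $A$. Below, \emph{the constants $C$ are independent of $A$}, of $h$ and of the screen. The $O(h^\infty)$ terms and the required smallness of $h$ may depend on $A$. Define
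$$\phi(s)=\int_{\{\rho\le-AhL\}}e^{is\rho(y)/h}\,w(y)\,\overline{B^*\mathsf e_z(y)}\,dy .$$
The integrand is supported in a fixed compact set, so $\phi$ is entire, and
\begin{equation}\label{half}
|e^{isAL}\phi(s)|\le C,\qquad|\phi''(s)|\le Ch^{-2}\qquad\text{for }\operatorname{Im}s\le0 .
\end{equation}
The omitted set $\{\rho>-AhL\}$ lies in the $AhL$-neighborhood of $D$. By Lemma \ref{spread}, including it would change $\phi$ and $\phi'$ by $O(h^\infty)$ on the real axis.

For $|s|\le s_0$, the function $e^{-isF/h}\mathsf e_z$ is microlocalized in $\{|z'-z_0|\le2\delta\}$. So \eqref{egorov} and Duhamel's formula give
$$e^{-is\rho/h}B^*\mathsf e_z=B^*e^{-isF/h}\mathsf e_z+O(h^\infty).$$
Since $v=Bw$ microlocally, we obtain, for $|s|\le s_0$,
\begin{equation}\label{phi}
\phi(s)=(v,e^{-isF/h}\mathsf e_z)+O(h^\infty),\qquad\phi'(0)=\frac ih(v,F\mathsf e_z)+O(h^\infty).
\end{equation}
In particular, $\phi(0)=V(z)(1+O(h^\infty))$. We set
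$$\Phi(s)=e^{isAL}\,\frac{\phi(s)}{\phi(0)},\qquad\sigma=h^{N_1+2},$$
and estimate $\Phi(-i\sigma)$ in two ways.

\smallskip
\emph{Step 3: lower bound.} Since $f(z)=0$, formulas \eqref{Fe}, \eqref{m2} and \eqref{m3} give $|(v,F\mathsf e_z)|\le ChL|V(z)|$. Hence $|\phi'(0)|\le CL|\phi(0)|$. By Taylor's formula and \eqref{half},
$$|\phi(-i\sigma)-\phi(0)|\le C\sigma L|\phi(0)|+C\sigma^2h^{-2}\le C\sigma L|\phi(0)|.$$
It follows that
\begin{equation}\label{lower}
\log|\Phi(-i\sigma)|\ge(A-C)\,\sigma L .
\end{equation}

\smallskip
\emph{Step 4: upper bound.} Apply \eqref{prop} with $k=3N_1+4$. We bound the term with profile $\mathsf e$ by \eqref{m1}, whose constant is exactly one, and the term with profile $sq_1$ by \eqref{m2}. The remainder is at most $\sigma h^{2N_1+1}$ for small $h$, while the right side of the second inequality in \eqref{m1} is at least $h^{2N_1+1}$. So, for real $|s|\le s_0$,
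$$|\phi(s)|\le(1+C|s|+\sigma)\,|V(z)|\,e^{L(\psi(z_s)-\psi(z))}.$$
Expanding $\psi(z_s)$, we get
$$\log|\Phi(s)|\le sL\,H_f\psi(z)+CLs^2+C|s|+C\sigma,\qquad|s|\le s_0 .$$
For all other real $s$, \eqref{half} and \eqref{m1} give $\log|\Phi(s)|\le CL$.

The function $\Phi$ is bounded and holomorphic in the lower half-plane, so
$$\log|\Phi(-i\sigma)|\le\frac1\pi\int_\R\frac{\sigma}{s^2+\sigma^2}\log|\Phi(s)|\,ds .$$
The term linear in $s$ integrates to zero over $[-s_0,s_0]$. The term $C|s|$ contributes at most $C\sigma\log(1/\sigma)\le C\sigma L$. Each remaining term, including the integral over $|s|>s_0$, contributes at most $C\sigma L$. Hence
$$\log|\Phi(-i\sigma)|\le C\sigma L .$$
For $A$ large, this contradicts \eqref{lower}.
\end{proof}

\section{Proof of the observability results}\label{s5}

\subsection{Proof of Theorem \ref{micro}}
By complex conjugation we may assume that $\tau=1$ on $\gamma$. Enlarging $J$ slightly if needed, we pick $t_0\in J$ such that $\gamma(t_0)$ is an interior point. By (F1), it suffices to show that $\gamma(t_0)\notin\WF(u)$.

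\smallskip
\emph{Frequency localization.} Let $y_1$ be a point of $\Omega$ or of $\overline G\cap\p\Omega$. Choose a chart of $Y$ at $y_1$, and a cutoff $\varphi$ of small support equal to $1$ near $y_1$. Let $\zeta\in C_c^\infty(I)$ equal $1$ near $J$, and put $W=\zeta(t)\varphi(y)\Ob u$. By (F1), $\widehat W$ decreases rapidly in a cone $|\eta|\ge C_0|\tau|$.

Take $\chi_0\in C_c^\infty((1/2,2))$ equal to $1$ near $1$, and $\chi_1\in C_c^\infty$ equal to $1$ on $\{|\eta|\le2C_0\}$. Set
$$W_h=h^{N_0}\chi_0(hD_t)\chi_1(hD_y)W .$$
We choose $N_0$ so large that $W_h$ tends to zero in $L^2$, in $L_t^\infty L^2_y$ and in $C^1$. Removing the factor $\chi_1(hD_y)$ changes $W_h$ by $O(h^\infty)$ in every Sobolev norm. As $\chi_0(hD_t)$ commutes with $\theta^{1/2}$, the hypothesis gives $\|\theta^{1/2}W_h\|_{L^2}=O(h^\infty)$ in the chart.

This bound also holds pointwise. Suppose that $|W_h(t,y)|=\eps$, with $y\in\overline G$ near $y_1$. Then $|W_h|\ge\eps/2$ on the ball of radius $\eps/2$ about $(t,y)$. By A1, this ball contains a ball of radius $c\eps$ on which $\theta\ge c\eps^\beta$. Hence $\eps^{\beta+n+3}\le C\|\theta^{1/2}W_h\|_{L^2}^2$, and
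\begin{equation}\label{null}
W_h(t,y)=O(h^\infty)\quad\text{uniformly for }t\in\R\text{ and }y\in\overline G\text{ near }y_1 .
\end{equation}

\smallskip
\emph{The screens.} First take for $y_1$ the base point of $\gamma(t_0)$. Put $v=W_h(t_0,\cdot)$, and let $z_0$ be the spatial position and covector of $\gamma(t_0)$. Each $z$ near $z_0$ determines a ray $\gamma^z$ near $\gamma$. Only frequencies $\tau>0$ have been kept, so $W_h$ solves a half-wave equation microlocally near $z_0$. Therefore $z_0\notin\WF_h(v)$ implies $\gamma(t_0)\notin\WF(u)$.

Next let $t_1\in J$ be a time at which $\gamma$ lies over a point $y_1\in\overline G$. We use the function $W_h$ attached to this point, with the same $N_0$.
\begin{itemize}
\item If $y_1\in\Omega$, we take $w=W_h(t,\cdot)$ for each $t$ in a small compact neighborhood of $t_1$. The map $\kappa$ is the broken flow from time $t_0$ to time $t$.
\item If $y_1\in\p\Omega$, we take $w=hW_h$, a function of $(t,y)\in\R^n$. The map $\kappa$ sends $z$ to the point of $T^*(\R\times\p\Omega)$ where its bicharacteristic is reflected near time $t_1$.
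\end{itemize}
Between $t_0$ and $t_1$ there are finitely many reflections, all hyperbolic and outside $\WF(g)$. At each of them the outgoing trace is microlocally minus the incoming one, and $h\p_nu$ is an elliptic operator applied to either. Composing the operators of (F3), localized at frequency $1/h$, we get $v=Bw$ microlocally near $z_0$, with $B$ as in (S1). In the first case $B$ depends smoothly on $t$.

The set of these times $t_1$ is compact, so finitely many of the above neighborhoods cover it. For $z$ close enough to $z_0$, every meeting of $\gamma^z$ with $\overline G$ during $J$ occurs at a point $\pi\kappa(z)$, for one of the corresponding maps $\kappa$.

By A1 there is $r>0$ such that, in the chart, each point of $\overline G$ near $y_1$ lies on the boundary of a Euclidean ball of radius $r$ contained in $G$. This includes the points of $G$, since a ball of radius $2r$ contains a ball of radius $r$ whose boundary passes through any prescribed point of it. In the boundary case the same holds for $\R\times G$. We take $r$ small, and let $D$ range over these balls near $y_1$, or near $(t_1,y_1)$. By \eqref{null}, we obtain a uniform collection of screens.

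Since $\gamma$ is screened, every $z$ near $z_0$ satisfies $\pi\kappa(z)\in\p D$ for one of them. Proposition \ref{max} gives $z_0\notin\WF_h(v)$. \qed

\subsection{Relaxed observation and unique continuation}
We prove Theorem \ref{main}(1). Write $o(U)=\theta^{1/2}\Ob u$ on $(0,T)\times Y$. Let $\mathcal F$ be the Fr\'echet space of those $U\in\X^1$ for which $o(U)\in H^k(0,T;L^2(Y))$ for all $k$.

Let $U\in\mathcal F$, and let $J\subset(0,T)$ be a compact interval of length $T_0$. By (F1), regularity in $t$ implies that $\Ob u$ is smooth in $(0,T)\times G$. The geometric hypotheses are invariant under time translation. If a ray glances during $J$, then $u$ is smooth along it by A2, (F1) and (F2). Every other ray is transversal and screened on $J$, and Theorem \ref{micro} applies. So $u$ is smooth on $J\times\overline\Omega$, and $\mathcal F\subset\X^2$.

By the closed graph theorem, there is $k\ge2$ such that
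$$\|U\|_{\X^2}\le C\big(\|o(U)\|_{H^k(0,T;L^2)}+\|U\|_{\X^1}\big),\qquad U\in\mathcal F .$$
On an interval, $\|o\|_{H^k}\le C(\|(1-\p_t)^ko\|_{L^2}+\|o\|_{L^2})$. We obtain the relaxed estimate
\begin{equation}\label{relax}
\|U\|_{\X^2}\le C\big(\|(1-\p_t)^ko(U)\|_{L^2}+\|U\|_{\X^1}\big),\qquad U\in\mathcal F .
\end{equation}

We remove the last term as in \cite{BLR}. The space
$$\mathcal N=\{U\in\X^1:\ (1-\p_t)^ko(U)=0\}$$
is contained in $\mathcal F$. By \eqref{relax} and the compactness of $\X^2\subset\X^1$, it has finite dimension. Being contained in $\X^2$, it is invariant under the generator $\mathcal A$ of the wave group. If $\mathcal N\ne\{0\}$, it contains an eigenvector. The corresponding solution is $e^{i\lambda t}\varphi$, with $\lambda$ real and $\varphi$ an eigenfunction of $\Delta$. Since $(1-i\lambda)^k\ne0$, we get $\Ob\varphi=0$ on $G$. Elliptic unique continuation gives $\varphi=0$. Hence $\mathcal N=\{0\}$.

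Suppose now that $U_j\in\mathcal F$, $\|U_j\|_{\X^1}=1$ and $(1-\p_t)^ko(U_j)\to0$ in $L^2$. By \eqref{relax}, a subsequence converges in $\X^1$ to a nonzero element of $\mathcal N$, which is impossible. So \eqref{relax} holds without its last term.

Finally, apply this estimate to $(1-\mathcal A)^{-k}U$, where $U\in\bigcap_s\X^s$. It gives $\|U\|_{\X^{2-k}}\le C\|o(U)\|_{L^2}$. By density, \eqref{obs} holds with $N=k-2$. \qed

\subsection{Proof of Corollary \ref{decay}}
Put $\mathsf r=(\Delta+\lambda^2)\varphi$. By Duhamel's formula, the solution with data $(\varphi,i\lambda\varphi)$ differs from $e^{i\lambda t}\varphi$ by at most $C\|\mathsf r\|_{L^2}$ in $L^2$, for $0\le t\le T$. So \eqref{obs} gives
$$\|\varphi\|_{H^{-N}}\le C\big(\|\theta^{1/2}\varphi\|_{L^2}+\|\mathsf r\|_{L^2}\big).$$
Splitting the spectrum at frequency $2\lambda$ gives $\|\varphi\|_{L^2}\le C\lambda^N\|\varphi\|_{H^{-N}}+C\|\mathsf r\|_{L^2}$. This proves \eqref{quasi}.

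Let $(-\Delta-\lambda^2+i\lambda\theta)\varphi=f$, with $\lambda$ real and $|\lambda|\ge1$. Then $|\lambda|\,\|\theta^{1/2}\varphi\|^2\le\|f\|\,\|\varphi\|$, and \eqref{quasi} yields $\|\varphi\|\le C|\lambda|^{2N+1}\|f\|$. By the Borichev--Tomilov theorem \cite{BT}, in the form of \cite[Prop.~2.4]{AL}, a bound $C|\lambda|^{1/a-1}$ for this resolvent is equivalent to energy decay at rate $t^{-2a}$ for data in $\X^2$. Here $1/a=2N+2$. \qed

\subsection{Proof of Theorem \ref{side}(1)}
Let $\mathcal F_K$ be the space of sources $g\in H^1$, supported in $\overline\Gamma_M$, such that $\WF(g)\subset K$ and $\p_nu\in H^k(0,T;L^2(O'))$ for all $k$. We claim that its elements are smooth.

Otherwise, choose $\varrho\in\WF(g)$ with the smallest time coordinate. By causality, $u$ is smooth before that time. By (F3), the outgoing ray $\gamma_\varrho$ is singular. By (F1), it remains singular throughout $I_\varrho$, where it avoids $K$. If it glances during $I_\varrho$, this contradicts A3 and (F2). If it does not, this contradicts Theorem \ref{micro}. The claim follows.

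Choose operators $Q_j$ of order $0$ with compactly supported kernels and microsupports disjoint from $K$. We take each one elliptic on the microsupport of the previous one, with elliptic sets exhausting the complement of $K$. Then $\mathcal F_K$ is a Fr\'echet space for the seminorms $\|g\|_{H^1}$, $\|Q_jg\|_{H^j}$ and $\|\p_nu\|_{H^j(0,T;L^2(O'))}$. It contains all smooth sources supported in $\overline\Gamma_M$. The closed graph theorem gives $N$ such that
$$\|g\|_{H^2}\le C\big(\|\p_nu\|_{H^N(0,T;L^2(O'))}+\|Q_Ng\|_{H^N}+\|g\|_{H^1}\big).$$

If \eqref{obs-side} failed with $Q=Q_N$, compactness would give a nonzero source $g\in H^1$, supported in $\overline\Gamma_M$, with $\p_nu=0$ on $(0,T)\times O'$. Both Cauchy data of $u$ would then vanish on $(-\infty,T)\times O'$. Tataru's theorem \cite{Tat}, in its global form \cite{KKL}, gives $u(t,x)=0$ for $t<T-\dist(x,O')$. By the choice of $T$, this region contains a neighborhood of $\overline\Gamma_M$. So $g=0$, a contradiction. \qed

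\section{Proof of the negative results}\label{s6}

\subsection{Proof of Theorems \ref{main}(2) and \ref{side}(2)}
This is the usual Gaussian beam argument. Suppose that a ray misses $\overline G$ during $[0,T]$. Then so does a nearby transversal ray. By (F4), there are solutions with $\|U_h\|_{\X^1}=1$, $\|U_h\|_{\X^2}\le C/h$ and $o(U_h)=O(h^\infty)$. Interpolation gives $\|U_h\|_{\X^{-N}}\ge ch^{N+1}$, so \eqref{obs} fails.

For Theorem \ref{side}(2), fix $Q$ and $T'\in(M,T)$. Suppose that $\gamma_\varrho$ is screened on no compact subinterval of $I_\varrho$. By A3 it is transversal on $I_\varrho$. Near its departure, and near its return if there is one, it stays away from $\overline{O'}$. So there are transversal rays, arbitrarily close to $\gamma_\varrho$, that miss $\overline{O'}$ from their departure until the corresponding return, or until time $T'$ if there is none. Choose one so close that its departure and return points lie over $\Gamma_M$ and outside the microsupport of $Q$.

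Take a Gaussian beam along this ray. Let it enter $\Omega$ at the departure point and leave at the return point, with no reflection at either. Up to $O(h^\infty)$, its trace for $t\le T'$ is a smooth source $g_h$ supported in $\Gamma_M$, and the beam is the solution of \eqref{source}. The left side of \eqref{obs-side} is bounded below by a power of $h$. The right side, in time $T'$, is $O(h^\infty)$. \qed

\subsection{Proof of Theorem \ref{rough}}
The construction uses the fractional Talbot effect \cite{BK}. The sign that drives it is familiar from the comb states of \cite{GKP}. A comb can be found near the integers at two times, and away from all half-integers at the middle time. No ray can do this.

Let $\T=\R/2\pi\Z$ and $\Omega=\T\times S^2_+$. The boundary has coordinates $(x,y)\in\T^2$, where $y$ is the longitude on the equator. Call a ray \emph{axial} if it has $x\equiv0$ and moves along the meridian that joins $y=0$ to $y=\pi$ through the pole. A ray close to an axial one is reflected at points $(x_0+mp,\,y_0+m\pi)$, $m\in\Z$, with $x_0,y_0,p$ small. The time between reflections is close to $\pi$.

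\smallskip
\emph{Step 1: the region.} Fix $\chi\in C_c^\infty((-1,1);[0,1])$, equal to $1$ on $[-\frac12,\frac12]$. For a large even integer $q$, put $d=2\pi/q$, $\eps=d^{1+\alpha}$, $\Lambda=\lceil q^{2/3}\rceil$, and
$$a_q(x)=\eps\sum_{k=1}^{\Lambda}\chi\Big(20\Big(\frac xd-k\Big)\Big),\qquad
b_q(x)=\eps\sum_{k=1}^{2\Lambda}\chi\Big(10\Big(\frac xd-\frac k2\Big)\Big).$$
Choose large $q_1<q_2<\cdots$ with $(\Lambda_{j+1}+1)d_{j+1}\le d_j/20$. Set $a=\sum a_{q_j}$ and $b=\sum b_{q_j}$. Each is a sum of disjoint bumps with uniformly bounded $C^{1,\alpha}$ norms, so $a,b\in C^{1,\alpha}$. Define
$$G=\{(x,y):\ a(x)<y<\pi+b(x)\}.$$

We claim that, for small $x_0,x_2$,
\begin{equation}\label{mid}
\min\big(a(x_0),a(x_2)\big)\le b\Big(\frac{x_0+x_2}2\Big).
\end{equation}
Suppose the left side is positive. Let $j$ be the smallest index for which $a_{q_j}$ is nonzero at one of the two points. The left side is then at most $\eps_j$. The two points lie within $d_j/20$ of $kd_j$ and $k'd_j$, with $1\le k\le\Lambda_j$ and $0\le k'\le\Lambda_j$. Their midpoint is within $d_j/20$ of $(k+k')d_j/2$, so $b=\eps_j$ there. This proves \eqref{mid}.

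During $[0,5\pi]$, a ray close to an axial one has three consecutive reflections at $(x_0,y_0)$, $(\frac{x_0+x_2}2,y_0+\pi)$ and $(x_2,y_0)$. If all three missed $\overline G$, we would have
$$b\Big(\frac{x_0+x_2}2\Big)<y_0<\min\big(a(x_0),a(x_2)\big),$$
contrary to \eqref{mid}. So every axial ray is screened on $[0,5\pi]$.

\smallskip
\emph{Step 2: the comb.} Let $\sum c_\nu e^{2\pi i\nu X}$ be a smooth, nonnegative, nonzero periodic function supported within $1/50$ of $\Z$. Put
$$\Pi(t,X)=\sum_\nu c_\nu\,e^{2\pi i\nu X-it\nu(\nu+1)/2}.$$
This function is $2\pi$-periodic in $t$. Since
$$(-1)^{\nu(\nu+1)/2}=\cos(\nu\pi/2)-\sin(\nu\pi/2),$$
$\Pi(\pi,\cdot)$ is a combination of the translates of $\Pi(0,\cdot)$ by $\pm1/4$. It is therefore supported within $1/50$ of $\frac14+\frac12\Z$. Moreover, $\p_t\Pi$ is a differential operator in $X$ applied to $\Pi$. Hence, at the times $t\in\pi\Z$, $\Pi$ vanishes to infinite order outside these supports.

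\smallskip
\emph{Step 3: the waves.} The Dirichlet eigenfunctions of $\Omega$ are $e^{ikx}Y_l^m$ with $l+m$ odd. Their frequencies are $\omega=(l(l+1)+k^2)^{1/2}$. For $|m|\le l/2$, the normal derivative of the normalized spherical harmonic $Y_l^m$ at the equator is $e^{imy}$ times a constant of modulus comparable to $l$. We may thus define a solution by prescribing its normal derivative.

Fix $\mu\in(1+\alpha,2)$, and write $l=q^2+\lambda$ and $k=q(\nu+\frac12)+\varkappa$. Let $u_q$ be the solution with
$$\p_nu_q=\sum\big(1-(-1)^{l+m}\big)\,c_\nu\,H_\lambda E_\varkappa S_m\,e^{i(kx+my-\omega t)}.$$
The sum is over integers $\lambda,\varkappa,m,\nu$ with $|\nu|\le q^{1/8}$, and
$$H_\lambda=\chi(\lambda q^{-1/2}),\quad E_\varkappa=\chi(\varkappa q^{-1/2})e^{-2i\varkappa q^{-1/3}},\quad S_m=\chi(mq^{-\mu})e^{-im\eps/2}.$$
The energy norm of $u_q$ is at most $q^{C_1}$, for some $C_1$.

Put $H(t)=\sum H_\lambda e^{-i\lambda t}$, $E(x)=\sum E_\varkappa e^{i\varkappa x}$ and $S(y)=\sum S_me^{imy}$. By Poisson summation, these functions and all their derivatives are $O(q^{-\infty})$ outside the respective sets
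$$\dist(t,2\pi\Z)\le q^{-1/3},\qquad q^{-1/3}\le x\le3q^{-1/3},\qquad0<y<\eps .$$
On the range of summation, expanding the square root gives
$$\omega=q^2+\tfrac58+\lambda+\tfrac12\nu(\nu+1)+\mathsf r,\qquad\mathsf r=O(q^{-3/8}).$$
If $\mathsf r$ were zero, $\p_nu_q$ would equal, up to $O(q^{-\infty})$,
\begin{equation}\label{model}
e^{iqx/2-i(q^2+5/8)t}\,E(x)\,\Pi(t,x/d)\,\big[H(t)S(y)-H(t-\pi)S(y-\pi)\big].
\end{equation}

By Step 2, the first term is $O(q^{-\infty})$ unless $0<y<\eps$ and $x/d$ is within $1/40$ of an integer in $[1,\Lambda]$. At such points $y<a(x)=\eps$, so they lie outside $G$.

The second term is $O(q^{-\infty})$ unless $\pi<y<\pi+\eps$, $x\in[q^{-1/3},3q^{-1/3}]$, and $x/d$ is within $1/40$ of $\frac14+\frac12\Z$. At such points $b_q(x)=0$, and the bumps of the other scales vanish too. So $y>\pi+b(x)$, and these points also lie outside $G$.

We now restore $\mathsf r$. For bounded $t$ and any $N$, the binomial and exponential series show that $e^{-it\mathsf r}$ equals, up to $O(q^{-N})$, a polynomial in $(\lambda,\nu,\varkappa)$. Its degree is independent of $q$, and its coefficients are bounded by a power of $q$. Each monomial replaces $H,\Pi,E$ in \eqref{model} by some of their derivatives, which have the same localization. Time derivatives of $\p_nu_q$ are treated in the same way. Thus, along $q=q_j$, the function $\p_nu_q$ and all its time derivatives are $O(q^{-\infty})$ on $G$, locally uniformly in $t$.

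\smallskip
\emph{Step 4: conclusion.} Let $u=\sum_jq_j^{-C_1-1}u_{q_j}$. It has finite energy, and $\p_nu\in C^\infty(\R;L^2(G))$.

Only $u_{q_j}$ contributes to the Fourier coefficient of $\p_nu$ at $(k,m)=(q_j/2,0)$. At $t=0$ this coefficient is at least $c_0q_j^{-C_1-1}$, with $c_0>0$. So $\p_nu$ is not smooth on $\R\times\p\Omega$. By Step 3, its singular support lies over the points $(0,0)$ and $(0,\pi)$. Since $|k|+|m|=o(\omega)$ on its spectrum, its wave front set has zero spatial covector. It therefore contains a reflection point of an axial ray $\gamma$. By (F3) and (F1), $u$ is singular along $\gamma$. \qed

\begin{thebibliography}{99}

\bibitem{AL} N. Anantharaman and M. L\'eautaud, \emph{Sharp polynomial decay rates for the damped wave equation on the torus}, Anal. PDE 7 (2014), 159--214.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992), 1024--1065.

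\bibitem{BK} M. V. Berry and S. Klein, \emph{Integer, fractional and fractal Talbot effects}, J. Modern Opt. 43 (1996), 2139--2164.

\bibitem{BT} A. Borichev and Y. Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. 347 (2010), 455--478.

\bibitem{BG1} N. Burq and P. G\'erard, \emph{Condition n\'ecessaire et suffisante pour la contr\^olabilit\'e exacte des ondes}, C. R. Acad. Sci. Paris S\'er. I 325 (1997), 749--752.

\bibitem{BG2} N. Burq and P. G\'erard, \emph{Stabilisation of wave equations on the torus with rough dampings}, Pure Appl. Anal. 2 (2020); arXiv:1801.00983.

\bibitem{BZ} N. Burq and C. Zuily, \emph{Concentration of Laplace eigenfunctions and stabilization of weakly damped wave equation}, Comm. Math. Phys. 345 (2016), 1055--1076.

\bibitem{CR} M. Combescure and D. Robert, \emph{Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow}, Asymptot. Anal. 14 (1997), 377--404.

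\bibitem{DZ} B. Dehman and E. Zuazua, \emph{Boundary sidewise observability of the wave equation}, arXiv:2310.19456.

\bibitem{GKP} D. Gottesman, A. Kitaev and J. Preskill, \emph{Encoding a qubit in an oscillator}, Phys. Rev. A 64 (2001), 012310.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{HPT} E. Humbert, Y. Privat and E. Tr\'elat, \emph{Observability properties of the homogeneous wave equation on a closed manifold}, Comm. Partial Differential Equations 44 (2019); arXiv:1607.01535.

\bibitem{JS} B. Jaye and R. Sethi, \emph{Quantitative uniqueness and rough damping on $\T^2$}, arXiv:2608.27544.

\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

\bibitem{LLT} I. Lasiecka, J.-L. Lions and R. Triggiani, \emph{Non homogeneous boundary value problems for second order hyperbolic operators}, J. Math. Pures Appl. 65 (1986), 149--192.

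\bibitem{LL} M. L\'eautaud and N. Lerner, \emph{Energy decay for a locally undamped wave equation}, Ann. Fac. Sci. Toulouse Math. 26 (2017); arXiv:1411.7271.

\bibitem{Le} G. Lebeau, \emph{Control for hyperbolic equations}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles, Saint-Jean-de-Monts, 1992.

\bibitem{MS} R. Melrose and J. Sj\"ostrand, \emph{Singularities of boundary value problems I, II}, Comm. Pure Appl. Math. 31 (1978), 593--617, and 35 (1982), 129--168.

\bibitem{Ng} L. V. Nguyen, \emph{On singularities and instability of reconstruction in thermoacoustic tomography}, arXiv:0911.5521.

\bibitem{Ra} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, MAA Stud. Math. 23 (1982), 206--248.

\bibitem{RT} J. Rauch and M. Taylor, \emph{Exponential decay of solutions to hyperbolic equations in bounded domains}, Indiana Univ. Math. J. 24 (1974), 79--86.

\bibitem{SZ} Y. Sarac and E. Zuazua, \emph{Sidewise control of 1-d waves}, arXiv:2101.00473.

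\bibitem{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).

\bibitem{SU} P. Stefanov and G. Uhlmann, \emph{Thermoacoustic tomography with variable sound speed}, Inverse Problems 25 (2009), 075011.

\bibitem{Tat} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995), 855--884.

\bibitem{Tay} M. Taylor, \emph{Pseudodifferential Operators}, Princeton University Press, 1981.

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
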